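\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ord}{ord}
\title{The sum-product exponent $27/22$ for general finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper raises the sum-product exponent for finite fields of arbitrary characteristic from $12/11$ to $27/22$, under a weaker condition on subfields. For difference sets and ratio sets the exponent obtained is $5/4$.
\end{abstract}

\section{Introduction}

Let $F$ be a finite field of characteristic $p$. For $A\subset F$, write
$$A+A:=\{a+b:a,b\in A\},\qquad A\cdot A:=\{ab:a,b\in A\}.$$
The sum-product problem asks how small these two sets can simultaneously be. Bourgain, Katz and Tao \cite{BKT} proved the first non-trivial bound, in prime fields. In a general finite field, dilates of subfields have to be excluded, and Katz and Shen \cite{KS} obtained the exponent $20/19$ under a condition of this kind. Roche-Newton \cite{ORN} improved their result as follows.

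\begin{theorem}\label{theorem:ORN}
Let $A\subset F^*$ satisfy $|A\cap(cG+d)|\leq\max\{|G|^{14/25},|A|^{6/7}\}$ for all subfields $G$ and all $c,d\in F$. Then
$$\max\{|A+A|,|A\cdot A|\}\gg\frac{|A|^{15/14}}{\log|A|}.$$
\end{theorem}

To our knowledge, the best exponent for small sets in arbitrary characteristic has remained that of Li and Roche-Newton \cite{LRN}.

\begin{theorem}\label{theorem:LRN}
Let $A\subset F^*$ satisfy $|A\cap cG|\leq|G|^{1/2}$ for all subfields $G$ and all $c\in F$. Then
$$\max\{|A+A|,|A\cdot A|\}\gg\frac{|A|^{12/11}}{(\log|A|)^{5/11}}.$$
\end{theorem}

Much more is known when $A$ is small in terms of the characteristic. Mohammadi and Stevens \cite{MS} reached the exponent $5/4$ for $|A|\ll p^{1/2}$. Recently Lewko \cite{Lewko} and, independently, Miao and Xie \cite{MX} proved the Szemer\'edi--Trotter bound for $m$ points and $n$ lines with an additional term $mn/p$. From it Lewko deduced the exponent $52/41-\epsilon$ for $|A|\leq p^{41/71}$, and $49/38-\epsilon$ for $|A|\leq p^{1/3}$. These results give nothing in a field such as $\mathbb F_{2^n}$. Yu's sharp refinement \cite{Yu} of the incidence bound must allow for subfields, and saves at most a factor $p^{1/2}$ over the elementary estimate. For multiplicative subgroups, sumset bounds uniform in $p$ are given in \cite{CCS}.

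This paper analyses what happens when the argument of Lewko and Miao--Xie breaks down in small characteristic, and shows that a set with small sumset and productset must then lie almost entirely in a dilate of a subfield. Write $A-A$ for the difference set and $A:A$ for the ratio set of $A$.

\begin{theorem}\label{theorem:main}
There is an absolute constant $C$ with the following property. Let $F$ be a finite field and let $A\subset F^*$, $|A|\geq2$. Suppose that
\begin{equation}\label{condition}
|A\setminus cG|\geq|A|^{1/2}
\end{equation}
for every $c\in F^*$ and every subfield $G\subseteq F$ with $|G|\leq|A|^{5/3}$. Then
\begin{equation}\label{sumproduct}
\max\{|A+A|,|A\cdot A|\}\gg\frac{|A|^{27/22}}{(\log|A|)^C}
\end{equation}
and
\begin{equation}\label{diffratio}
\max\{|A-A|,|A:A|\}\gg\frac{|A|^{5/4}}{(\log|A|)^C}.
\end{equation}
\end{theorem}

For comparison, $15/14=1.071\ldots$, $12/11=1.090\ldots$ and $27/22=1.227\ldots$.

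\subsection{Some remarks concerning Theorem \ref{theorem:main}}

If $|G|\leq|A|^{5/3}$, the hypothesis of either earlier theorem gives $|A\cap cG|\leq|A|^{14/15}$, and hence \eqref{condition} once $A$ is large. So Theorem \ref{theorem:main} contains both. The proof also gives \eqref{sumproduct} for the pairs $A+A,\ A:A$ and $A-A,\ A\cdot A$, improving the exponent in the sum-ratio estimate of \cite{ratio}. We have not reached $5/4$ in \eqref{sumproduct}; the whole loss occurs in Lemma \ref{theorem:differences}.

The lines used in the proof are those of Elekes \cite{Elekes}. The interpolation step and Lemma \ref{theorem:bezout} are dual forms of arguments in \cite{Lewko} and \cite{MX}, and Hasse derivatives were brought into that method by Yu \cite{Yu}. The use of lacunary polynomials to detect subfields goes back to R\'edei \cite{Redei}. Lemma \ref{theorem:good} adapts the third moment argument of Schoen and Shkredov \cite{SS} and Li \cite{Li}, which rests on the Katz--Koester inclusion \cite{KK}, and the chain of subsets in Section \ref{section:end} is a regularisation of the kind used in \cite{RSS}.

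There are two main new steps. First, too many incidences force the points on a typical line to be roots of a lacunary polynomial whose coefficients have small degree (Lemmas \ref{theorem:fewlines}--\ref{theorem:lacunary}). This alone leads to the exponent $6/5$. Second, comparing the interpolating polynomial with its translates turns multiplicative structure into stronger additive structure, and vice versa (Lemma \ref{theorem:key}(ii)).

\subsection{Notation}

Logarithms are to base $2$, and $N=|A|$. We write $X\ll Y$ if $X\leq CY$, and $X\lesssim Y$ if $X\leq C(\log N)^CY$, for an absolute constant $C$.

The phrase ``the two groups'' refers to $(F,+)$ and $(F^*,\cdot)$. Arguments valid in either are written additively. Let $r_B(z)$ be the number of representations $z=b-b'$ with $b,b'\in B$, and let $E(B,B')=\sum_zr_B(z)r_{B'}(z)$ be the energy. By Cauchy--Schwarz, $E(B,B')\geq|B|^2|B'|^2/|B\pm B'|$. By the triangle inequality in $\ell^2$, the function $E(B,\cdot)^{1/2}$ is subadditive on disjoint unions.

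\section{Preliminary results}

Let $k$ be the algebraic closure of $F$, and identify the line $y=\alpha x+\beta$ with the pair $(\alpha,\beta)$. All lines considered are non-vertical. For non-zero $f\in k[\alpha,\beta,x]$, let $d(f)$ be its total degree in $\alpha,\beta$, let $e(f)$ be its degree in $x$, and put
$$P(f):=\{(s,t)\in k^2:f(\alpha,t-\alpha s,s)=0\text{ in }k[\alpha]\}.$$
Define polynomials $D_jf$ by
\begin{equation}\label{shift}
f(\alpha+\tau,\beta-\tau x,x)=\sum_j\tau^jD_jf(\alpha,\beta,x).
\end{equation}
When $D_jf\neq0$, it is immediate that $d(D_jf)\leq d(f)-j$, $e(D_jf)\leq e(f)+j$ and $P(f)\subseteq P(D_jf)$. For a line $\ell$, let $\ord_\ell f$ be the least $j$ such that $D_jf(\ell,x)\neq0$ in $k[x]$, or $\infty$ if there is none.

\begin{lemma}\label{theorem:bezout}
Let $f,g\in k[\alpha,\beta,x]$ be non-zero.

(i) If $\ell$ contains $r$ points of $P(f)$, then $\ord_\ell f\geq r-e(f)$.

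(ii) If $f,g$ are coprime, then $\sum_\ell\min\{\ord_\ell f,\ord_\ell g\}\leq d(f)d(g)$.

(iii) If $f,g$ are coprime, then $|P(f)\cap P(g)|\leq d(f)e(g)+d(g)e(f)$.
\end{lemma}

\begin{proof}
For (i), the polynomial $D_jf(\ell,x)$ has $r$ roots and degree at most $e(f)+j$, so it vanishes when $j<r-e(f)$.

For (ii), Gauss's lemma shows that $f$ and $g$ define curves without a common component in the $(\alpha,\beta)$-plane over $k(x)$. Their intersection multiplicity at $\ell$ is at least the smaller of their orders of vanishing along any one line through $\ell$. Take the line with direction $(1,-x)$ and apply B\'ezout's theorem.

For (iii), regard $f$ and $g$ as coprime elements of $k(\alpha)[\beta,x]$. Distinct points $(s,t)\in P(f)\cap P(g)$ give distinct common zeros $(t-\alpha s,s)$. Now apply B\'ezout's theorem in $\mathbb P^1\times\mathbb P^1$.
\end{proof}

\begin{lemma}\label{theorem:fewlines}
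Let $f$ be irreducible, with $d=d(f)\geq1$ and $e=e(f)\geq1$. Then at most $4d^2/e$ lines $\ell$ satisfy $\ord_\ell f\geq e$.
\end{lemma}

\begin{proof}
Choose distinct $x_1,\dots,x_{2e}\in k$ such that each $f(\alpha,\beta,x_i)$ has degree $d$. We seek $g\neq0$ with $d(g)\leq4d$ and $e(g)\leq e-1$ such that $f(\alpha,\beta,x_i)$ divides $g(\alpha,\beta,x_i)$ for every $i$. Each $i$ imposes at most $d(4d+1)$ linear conditions, while there are $e(4d+1)(2d+1)$ coefficients. So $g$ exists, and it is coprime to $f$ because $e(g)<e$.

Suppose that $\ord_\ell f\geq e$ and $j<e$. Setting $x=x_i$ in \eqref{shift} and using the divisibility gives $D_jg(\ell,x_i)=0$ for all $i$. Since $D_jg(\ell,x)$ has degree at most $2e-2$, it is zero. Thus $\ord_\ell g\geq e$, and Lemma \ref{theorem:bezout}(ii) completes the proof.
\end{proof}

The next two lemmas deal with small characteristic. Powers of $p$ include $1$.

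\begin{lemma}\label{theorem:frobenius}
Suppose that $f\notin k[x,\alpha x+\beta]$. There is a power $Q\leq d(f)$ of $p$ such that $D_jf=0$ unless $Q\mid j$, and
$$0\neq D_Qf=vx^Q+w,$$
where $v,w\in k[\alpha,\beta,x]$ have degree at most $e(f)$ in $x$. Moreover, $\ord_\ell D_Qf\geq\ord_\ell f-Q$ for every line $\ell$.
\end{lemma}

\begin{proof}
Put $y=\alpha x+\beta$. In the variables $\alpha,x,y$, the substitution \eqref{shift} is simply $\alpha\mapsto\alpha+\tau$. Take $Q$ maximal with $f\in k[\alpha^Q,x,y]$. Then \eqref{shift} is a polynomial in $\tau^Q$, and $D_Qf$ is the derivative of $f$ with respect to $\alpha^Q$. This is non-zero by maximality, so $Q\leq d(f)$. Making the substitution in $D_Qf$ gives the derivative of \eqref{shift} with respect to $\tau^Q$, which proves the last assertion.

Since $y^Q=\alpha^Qx^Q+\beta^Q$, we may write
$$f=\sum_{i,j}\alpha^{Qi}\beta^{Qj}h_{ij}(x,y),\qquad\deg_yh_{ij}<Q.$$
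Each $h_{ij}(x,\alpha x+\beta)$ has degree less than $Q$ in $\alpha,\beta$. So different summands share no monomial in $\alpha,\beta,x$, and each has degree at most $e(f)$ in $x$. Finally,
$$D_Qf=\sum_{i,j}\left(i\alpha^{Q(i-1)}\beta^{Qj}-jx^Q\alpha^{Qi}\beta^{Q(j-1)}\right)h_{ij}(x,\alpha x+\beta),$$
which has the required form.
\end{proof}

\begin{lemma}\label{theorem:lacunary}
Let $e\geq1$, let $Q$ be a power of $p$, and let $v,w\in k[x]$ have degree at most $e$, with $vx^Q+w\neq0$. Let $B\subset F^*$ be a set of more than $2e$ roots of $vx^Q+w$. Then either $E(B,B)\leq4e|B|^2$ in one of the two groups, or $|B\setminus cG|\leq e$ for some $c\in F^*$ and some subfield $G\subseteq F$ with $|G|\leq\max\{Q,e\}$.
\end{lemma}

\begin{proof}
As $|B|>e$, both $v$ and $w$ are non-zero. Put $\psi=-w/v$, and suppose that both energies exceed $4e|B|^2$. Then, in each group, more than $2e$ elements $s$ satisfy $r_B(s)>2e$.

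If $x,x+s\in B$, then eliminating $x^Q$ gives
$$s^Qv(x)v(x+s)+w(x+s)v(x)-w(x)v(x+s)=0,$$
an equation of degree at most $2e$ in $x$. Therefore $\psi(x+s)-\psi(x)$ is independent of $x$ for more than $2e$ values of $s$. The numerator of $\psi(x+s)-\psi(x)-\psi(z+s)+\psi(z)$ has degree at most $2e$ in $s$, so the same holds for all $s\in k$. It follows that $\psi$ has no finite pole, and that $\psi-\psi(0)$ is an additive polynomial.

If $x,sx\in B$, then $w(sx)v(x)=s^Qw(x)v(sx)$. So $\psi(sx)/\psi(x)$ is independent of $x$ for more than $2e$ values of $s$. The numerator of $\psi(sx)\psi(z)-\psi(sz)\psi(x)$ has degree at most $2e$ in $s$, so this holds for all $s\in k^*$. Hence $\psi$ has no zero in $k^*$, and $\psi=ax^j$, where $j\leq e$ is zero or a power of $p$.

At least $|B|-e\geq2$ elements of $B$ satisfy $x^Q=ax^j$. This excludes $j=0$. It also excludes $j=Q$, which would force $a=1$ and $vx^Q+w=0$. The ratios of these elements lie in the subfield $G=\{z\in F:z^Q=z^j\}$, which has at most $\max\{Q,e\}$ elements.
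\end{proof}

The remaining two lemmas hold in any abelian group.

\begin{lemma}\label{theorem:differences}
Let $N/8\leq|U|\leq N$ and $K,\Delta\geq1$. Suppose that either $|U-U|\leq KN$, or $|U+U|\leq KN$ and $\Delta=K^{2/5}$. Then there are $J\in[1,\Delta]$ and a set $T$ such that
$$\sum_{s\in T}r_U(s)\gtrsim\frac{N^2}{J},\qquad r_U(s)\gtrsim\frac{J^2N}{K\Delta}\quad\text{for all }s\in T.$$
\end{lemma}

\begin{proof}
If $\gg N^2$ pairs from $U$ have their differences in a set of size $\ll K\Delta N$, then the popular differences among them give the conclusion with $J=1$. This settles the case $|U-U|\leq KN$.

In the other case let $T_0=\{s:r_U(s)\geq\Delta N/K\}$. If $\sum_{s\in T_0}r_U(s)\geq N^2/\Delta$, take $T=T_0$ and $J=\Delta$. So assume the contrary, whence $|T_0|\leq KN/\Delta^2$.

Put $q=|U|^2/(2KN)$. For at least $|U|^2/2$ pairs $(a,b)\in U^2$ there are at least $q$ elements $c\in U$ with $a+b-c\in U$. Call such a pair \emph{tame} if at least $q/2$ of these $c$ satisfy $a-c,b-c\in T_0$. A tame pair has $r_{T_0}(a-b)\geq q/2$, so the differences of tame pairs lie in a set of size at most
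$$2|T_0|^2/q\ll K^3N/\Delta^4=K\Delta N.$$
If half of our pairs are tame, the first paragraph applies.

Otherwise, by the symmetry between $a$ and $b$, there are $\gg N^3/K$ triples $(a,b,c)\in U^3$ with $a+b-c\in U$ and $a-c\notin T_0$. That is, $\sum_{s\notin T_0}r_U(s)^2\gg N^3/K$. Dyadic pigeonholing gives $t\leq\Delta N/K$ and a set $T$ on which $t\leq r_U<2t$, with $\sum_{s\in T}r_U(s)\gtrsim N^3/(Kt)$. This sum is at most $N^2$, so $t\gtrsim N/K$. Take $J=\max\{1,tK/N\}$, and note that $t\gtrsim JN/K\geq J^2N/(K\Delta)$.
\end{proof}

A \emph{configuration on} a set $X$ is a triple $(Y,Z,b)$, consisting of non-empty finite subsets $Y,Z$ of the group and a positive integer $b$, such that for every $y\in Y$ at least $b$ elements $x\in X$ satisfy $x+y\in Z$.

\begin{lemma}\label{theorem:configuration}
Let $|X|\leq N$, and suppose that at least $M\geq1$ pairs $(x,w)\in X\times W$ satisfy $x+w\in\Sigma$. Then there is a configuration on $X$ with
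$$\frac{|Y|b^3}{|Z|^2}\gtrsim\frac{M^3}{|W|^2|\Sigma|^2},\qquad b\gtrsim\frac{M}{\min\{|W|,|\Sigma|\}},\qquad\frac{|Z|}{b}\lesssim\frac{|W||\Sigma|}{M}.$$
\end{lemma}

\begin{proof}
Replacing $(W,\Sigma)$ by $(-\Sigma,-W)$ if necessary, assume that $|W|\leq|\Sigma|$. Take $Z=\Sigma$. Dyadic pigeonholing gives $Y\subseteq W$ and $b$ with $|Y|b\gtrsim M$, and all three bounds follow.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}

Fix a sign $\pm$ in each of the two groups, and let $K$ be the least number such that $|A\pm A|\leq KN$ in both. Put $\Delta=1$ if both signs are minus, and $\Delta=K^{2/5}$ otherwise. Put $L=N/K^4$. Both \eqref{sumproduct} and \eqref{diffratio} amount to $L\lesssim\Delta$. So suppose, for a contradiction, that $N$ is large and
\begin{equation}\label{assumption}
L\geq H^2\Delta,\qquad H:=(\log N)^{C_0}.
\end{equation}
Here $C_0$ is a large absolute constant. No implied constant below depends on $C_0$, so any fixed positive power of $H$ dominates the factors hidden by $\lesssim$.

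The first task is to remove the parts of $A$ that lie in subfields. Call $cG$ \emph{heavy} if $G$ is a subfield with $|G|\leq N^{5/3}$ and $|A\cap cG|>\sqrt{KN}$. Subsets $B,B'$ of distinct dilates of $G$ satisfy $|B\pm B'|=|B||B'|$ in $(F,+)$, so each $G$ has at most one heavy dilate. Hence there are at most $2\log N$ heavy sets.

If they cover half of $A$, then some $B=A\cap cG$ has $|B|\geq N/(4\log N)$. In either group, the sets $a\pm B$ are disjoint for elements $a$ in different cosets of the relevant subgroup. So $A$ meets at most $KN/|B|$ additive cosets of $cG$, and at most $KN/|B|$ multiplicative cosets of $G^*$. An element $a\notin cG$ is determined by its two cosets, since $g\in G$ and $(g-1)a\in cG$ imply $g=1$. Therefore $|A\setminus cG|\leq16K^2(\log N)^2<N^{1/2}$, contrary to \eqref{condition}.

Deleting the heavy sets thus leaves $A_0\subseteq A$ with $|A_0|\geq N/2$ and
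\begin{equation}\label{light}
|A_0\cap cG|\leq\sqrt{KN}\quad\text{whenever }|G|\leq N^{5/3}.
\end{equation}

\subsection{Finding a good subset}

For $U\subseteq A$ let $T_t(U)=\{z:r_U(z)\geq t\}$, and define
$$h(U):=\max\ \min\left\{\frac{K\Delta t}{N},\ \frac{K^2\Delta t^3|T_t(U)|}{N^4}\right\},$$
where the maximum is over both groups and all integers $t\geq1$. This quantity increases with $U$. If $|U|\geq N/4$, then $E(U,U)\gg N^3/K$, so some $t$ has $t^2|T_t(U)|\gtrsim N^3/K$. As $t|T_t(U)|\leq N^2$, this $t$ is $\gtrsim N/K$. Hence
\begin{equation}\label{hrange}
\Delta\lesssim h(U)\leq K\Delta.
\end{equation}

Say that $X\subseteq U$ is \emph{$\lambda$-good for $U$}, in one of the groups, if there is a set $S\subseteq U\pm U$ such that every $x\in X$ has $x\pm u\in S$ for at least $|U|/10$ elements $u\in U$, and
\begin{equation}\label{hereditary}
E(U,S')\geq\frac{N|S'|^2}{\lambda K}\quad\text{for all }S'\subseteq S.
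\end{equation}
This property is preserved when $\lambda$ is increased.

\begin{lemma}\label{theorem:good}
Let $U\subseteq A$ with $|U|\geq N/4$. There are $\lambda\lesssim h(U)$ and $X\subseteq U$, with $|U\setminus X|\leq N/(\log N)^2$, such that $X$ is $\lambda$-good for $U$ in both groups.
\end{lemma}

\begin{proof}
Fix a group and $\lambda>0$. Starting from $U\pm U$, repeatedly delete subsets that violate \eqref{hereditary}. Let $S$ be what remains and let $R$ be the union of the deleted sets. By subadditivity,
\begin{equation}\label{Renergy}
E(U,R)\leq\frac{N|R|^2}{\lambda K}\leq\frac{KN^3}{\lambda}.
\end{equation}
Let $X'$ be the set of $x\in U$ with $x\pm u\in S$ for fewer than $|U|/10$ elements $u\in U$. It suffices to show that $|X'|>N/(2(\log N)^2)$ implies $h(U)\gtrsim\lambda$.

Let $U'$ be the set of $u\in U$ such that $x\pm u\in R$ for at least two thirds of the $x\in X'$. Then $|U'|\geq7|U|/10$. Write $r=r_{U'}$, and apply Lemma \ref{theorem:differences} to $U'$ to obtain $J$ and $T$. By \eqref{Renergy}, $\sum_{s\in T}r(s)r_R(s)\leq KN^3/\lambda$. So, at the cost of half of $\sum_{s\in T}r(s)$, we may assume that
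$$r_R(s)\lesssim JKN/\lambda\quad\text{for all }s\in T.$$

For $s\in T$ let $U_s=U'\cap(U'-s)$, a set of size $r(s)$. For each $u\in U_s$, at least a third of the $x\in X'$ have both $x\pm u$ and $x\pm(u+s)$ in $R$. On these pairs $(x,u)$, the element $x\pm u$ takes at most $r_R(s)$ values. By Cauchy--Schwarz,
$$\sum_zr_U(z)r_{U_s}(z)\geq\frac{|X'|^2r(s)^2}{9r_R(s)}\geq2t_0r(s)^2$$
for some $t_0\gtrsim\lambda N/(JK)$ independent of $s$. The terms with $r_U(z)<t_0$ contribute at most $t_0r(s)^2$. Summing over $s\in T$, and using $\sum_sr_{U_s}(z)\leq r_U(z)^2$, gives
$$\sum_{z:\,r_U(z)\geq t_0}r_U(z)^3\geq t_0\sum_{s\in T}r(s)^2\gtrsim\frac{\lambda N}{JK}\cdot\frac{N^2}{J}\cdot\frac{J^2N}{K\Delta}=\frac{\lambda N^4}{K^2\Delta}.$$
Hence some integer $t\geq t_0$ has $t^3|T_t(U)|\gtrsim\lambda N^4/(K^2\Delta)$. Since $J\leq\Delta$, it also has $K\Delta t/N\gtrsim\lambda$. Thus $h(U)\gtrsim\lambda$.
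\end{proof}

\subsection{Application of the polynomial lemmas}

To a configuration $(Y,Z,b)$ attach the quantities
$$\Lambda:=\frac{|Y|b^3}{K^2N|Z|^2},\qquad\Theta:=\Lambda b.$$
The first measures how far the Szemer\'edi--Trotter bound fails for the points and lines constructed below. Call the configuration \emph{admissible} if $KN|Z|/b\leq N^{5/3}/H$.

\begin{lemma}\label{theorem:key}
Let $\Gamma_1,\Gamma_2$ be the two groups, in either order. Let $X\subseteq U\subseteq A_0$ with $|U|\geq N/4$, and let $(Y,Z,b)$ be an admissible configuration on $X$ in $\Gamma_2$.

(i) We have $\Theta\lesssim KN$.

(ii) Suppose that $X$ is $\lambda$-good for $U$ in $\Gamma_1$, where $\lambda\geq1$, and that $\Lambda\geq H\lambda$. Then there is a configuration $(Y',Z',b')$ on $U$ in $\Gamma_1$ with
$$\Theta'\gtrsim\frac{KL}{\lambda}\,\Theta,\qquad\frac{|Z'|}{b'}\lesssim\frac{KN}{\Theta}.$$
\end{lemma}

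\begin{proof}
As $b\leq N$, part (i) is trivial if $\Lambda\lesssim1$. So in both parts we may assume that $\Lambda$ exceeds a suitable absolute power of $\log N$. The same is then true of $b$, because $|Y|b\leq N|Z|$ and $b\leq|Z|$ give $\Lambda\leq b$. In (i) put $S=U\pm U\subseteq\Gamma_1$, and in (ii) take $S$ from the definition of goodness.

Identify $\Gamma_1\times\Gamma_2$ with $F\times F^*$. In field notation, translation by $g=(s,c)$ is the affine map $(x,y)\mapsto(x+s,cy)$, and the translates of the line $y=x$ are all distinct. Write $\ell(u,y)$ for its translate by $(u,y)\in\Gamma_1\times\Gamma_2$. The map $g$ lifts to $(\alpha,\beta,x)\mapsto(c\alpha,c(\beta-\alpha s),x+s)$, and so acts on polynomials. This action preserves irreducibility and both degrees, and satisfies $P(gf)=gP(f)$ and $\ord_{g\ell}(gf)=\ord_\ell f$.

Consider the $n=|U||Y|$ lines $\ell(u,y)$ with $u\in\pm U$ (for the sign fixed in $\Gamma_1$) and $y\in Y$. For each $y$, fix $b$ elements $x\in X$ with $x+y\in Z$. For these $x$, mark the incidence of the point $(x+u,x+y)$ with $\ell(u,y)$ whenever $x+u\in S$. There are at least $nb/10$ marked incidences, with at most $b$ on any line and at most $N$ at any point. Only marked incidences are counted from now on.

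By dyadic pigeonholing, there is a set $\mathcal P\subseteq S\times Z$ of $m$ points, whose numbers of incidences agree up to a factor $2$, and which carries $I\gtrsim nb$ incidences. Write $m=\delta KN|Z|$, so that $\delta\leq1$ and
\begin{equation}\label{excess}
\frac{nb^3}{m^2}\gg\frac{\Lambda}{\delta^2}.
\end{equation}

Put $e=\lfloor I/(16n)\rfloor$ and $d=\lceil32mn/I\rceil\lesssim m/b$. Then $e\leq N$, and $d\leq N^{5/3}$ by admissibility. For polynomials with $d(f)\leq d$ and $e(f)\leq e$, the requirement $\mathcal P\subseteq P(f)$ consists of at most $m(d+1)$ linear conditions on $(e+1)(d+1)(d+2)/2$ coefficients. As $(e+1)d>2m$, there is a non-zero solution.

Let $f_i$ be its pairwise non-proportional irreducible factors, with $d_i=d(f_i)$ and $e_i=e(f_i)$. Thus $\sum d_i\leq d$ and $\sum e_i\leq e$. Partition $\mathcal P$ into sets $\mathcal P_i\subseteq P(f_i)$, and ignore the indices for which $\mathcal P_i$ is empty. Let $r_i(\ell)$ be the number of incidences between $\mathcal P_i$ and $\ell$. We discard the pairs $(i,\ell)$ in four successive cases.

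\textbf{Case 1:} $r_i(\ell)\leq2e_i$. These pairs carry at most $2en\leq I/8$ incidences.

\textbf{Case 2:} $e_i=0$. If $(s,t)\in\mathcal P_i$, then $f_i$ is proportional to $\beta+\alpha s-t$, so $\mathcal P_i$ is a single point. There are at most $d$ such points. Since two points determine a line, they carry at most $n+d^2$ incidences.

\textbf{Case 3:} $f_i=\phi(x,\alpha x+\beta)$ for a polynomial $\phi$. Then $P(f_i)$ is the irreducible curve $\phi=0$, of degree $e_i$. As $r_i(\ell)>e_i$, this curve is $\ell$. So there are at most $e$ such pairs, and they carry at most $eb\leq en\leq I/16$ incidences.

For each pair that is left, Lemma \ref{theorem:bezout}(i) gives
\begin{equation}\label{order}
\ord_\ell f_i\geq r_i(\ell)/2\geq e_i\geq1,
\end{equation}
and Lemma \ref{theorem:frobenius} provides a power $Q_i\leq d_i$ of $p$.

\textbf{Case 4:} $D_{Q_i}f_i(\ell,x)=0$. Then $\ord_\ell f_i\geq2Q_i$, so $\ord_\ell D_{Q_i}f_i\geq\frac12\ord_\ell f_i\geq r_i(\ell)/4$. The non-zero polynomial $D_{Q_i}f_i$ has smaller degree than $f_i$ in $\alpha,\beta$, and is therefore coprime to it. By Lemma \ref{theorem:bezout}(ii), these pairs carry at most $4\sum d_i^2\leq4d^2$ incidences.

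Now $n\lesssim I/b$, and $d^2\lesssim I/\Lambda$ by \eqref{excess}. So the surviving pairs carry at least $I/2$ incidences.

Fix a surviving pair $(i,\ell)$, and let $B\subseteq A_0$ be the set of parameters $x$ of its $r_i(\ell)$ incidences. The abscissae of the corresponding points form an additive translate $B+s$, and they are roots of the non-zero polynomial $D_{Q_i}f_i(\ell,x)$. Since $(x+s)^{Q_i}=x^{Q_i}+s^{Q_i}$, Lemma \ref{theorem:frobenius} shows that Lemma \ref{theorem:lacunary} applies to $B$. Both energies of $B$ are at least $|B|^4/(KN)$, so its first alternative gives $|B|^2\leq4e_iKN$. The second gives $|B|/2\leq|B|-e_i\leq\sqrt{KN}$, by \eqref{light}.

Let $n_i$ be the number of lines surviving with $i$, and let $I_i$ be the number of incidences these pairs carry. The last paragraph, together with \eqref{order} and Lemma \ref{theorem:fewlines}, shows that
\begin{equation}\label{pieces}
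I_i\leq2n_i\sqrt{e_iKN},\qquad n_ie_i\leq4d_i^2.
\end{equation}
Hence $I/2\leq\sum I_i\leq4d\sqrt{nKN}$. This gives $nb^4/m^2\lesssim KN$, and (i) follows from \eqref{excess}.

\medskip
For (ii), keep only the indices with $I_i\geq Id_i/(8d)$. They carry at least $3I/8$ incidences, and so account for $\gg m$ points. By dyadic pigeonholing, restrict further to indices with $\mu\leq|\mathcal P_i|<2\mu$, in such a way that the union $\mathcal P^*$ of their sets $\mathcal P_i$ has $|\mathcal P^*|\gtrsim m$. Only these indices are used below. For each of them $n_i\geq I_i/b\gtrsim nd_i/d$, so \eqref{pieces} gives
\begin{equation}\label{esum}
\sum_ie_i\lesssim d^2/n.
\end{equation}

Divide the indices into classes according to the $\Gamma_1$-orbit of $f_i$, with proportional polynomials identified. For a class $O$, choose one of its polynomials $f_O$, let $V_O\subseteq\Gamma_1$ be the stabiliser of $f_O$, and put
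$$W_O:=\{g\in\Gamma_1:gf_O=f_i\text{ for some }i\in O\}.$$
This is a union of $|O|$ cosets of $V_O$.

\textbf{Claim 1:} Every class satisfies $E(U,W_O)\gtrsim\Theta|W_O|^2/(\delta^2K)$.

Write $E=E(U,W_O)$ and $n_O=\sum_{i\in O}n_i$. There are $|V_O|n_O$ pairs $(g,\ell)$ such that $gf_O=f_i$ for some $i\in O$ and $(i,\ell)$ survives. For each of them, $f_O$ has order at least $e(f_O)$ at the line $g^{-1}\ell$. Since $g^{-1}\ell(u,y)=\ell(u-g,y)$, at most $|Y|E$ ordered couples of such pairs give the same line. By Cauchy--Schwarz and Lemma \ref{theorem:fewlines},
$$\frac{|V_O|^2n_O^2}{|Y|E}\leq\frac{4d(f_O)^2}{e(f_O)}.$$
Both degrees are constant on $O$, so \eqref{pieces} now gives
$$\frac{I|O|d(f_O)}{8d}\leq\sum_{i\in O}I_i\leq\frac{4d(f_O)\sqrt{KN|Y|E}}{|V_O|}.$$
Rearranging and using \eqref{excess}, we obtain the claim:
$$\frac{E}{|W_O|^2}\gg\frac{I^2}{d^2KN|Y|}\gtrsim\frac{nb^4}{m^2K}\gg\frac{\Theta}{\delta^2K}.$$

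\textbf{Claim 2:} Some class satisfies $E(U,W_O)\gtrsim\delta N^2|W_O|/\lambda$.

For $z\in Z$ let $S_z=\{s\in S:(s,z)\in\mathcal P^*\}$. By \eqref{hereditary} and Cauchy--Schwarz,
\begin{equation}\label{overlap}
\sum_{g\in\Gamma_1}r_U(g)\sum_{i,j}|\mathcal P_i\cap g\mathcal P_j|=\sum_{z\in Z}E(U,S_z)\geq\frac{N|\mathcal P^*|^2}{\lambda K|Z|}\gtrsim\frac{\delta mN^2}{\lambda}.
\end{equation}
By Lemma \ref{theorem:bezout}(iii), \eqref{esum} and \eqref{excess}, the terms with $f_i\neq gf_j$ contribute at most
$$N^2\sum_{i,j}(d_ie_j+d_je_i)\lesssim\frac{N^2d^3}{n}\lesssim\frac{\delta^2mN^2}{\Lambda}.$$
As $\Lambda\geq H\lambda$, this is less than half of the left side of \eqref{overlap}. For the other terms, observe that
$$E(U,W_O)=\sum_{w,w'\in W_O}r_U(w-w')=|V_O|\sum_{i,j\in O}\ \sum_{g:\,gf_j=f_i}r_U(g).$$
Their contribution is therefore at most
$$2\mu\sum_O|O|\frac{E(U,W_O)}{|W_O|}\leq2m\max_O\frac{E(U,W_O)}{|W_O|},$$
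and Claim 2 follows.

Let $W=W_O$ be given by Claim 2, and let $E=E(U,W)$. Claim 1, and the product of the two claims, give
\begin{equation}\label{Wenergy}
E\gtrsim\frac{\Theta|W|^2}{K},\qquad E^2\gtrsim\frac{\Theta N^2|W|^3}{\lambda K}.
\end{equation}
By dyadic pigeonholing there are $t$ and a set $\Sigma$, each element of which has at least $t$ representations in $U+W$, with $|\Sigma|t^2\gtrsim E$. Since $|\Sigma|t\leq N|W|$, we have $t\gtrsim E/(N|W|)$. Lemma \ref{theorem:configuration}, with $M=|\Sigma|t$, yields a configuration on $U$ such that
$$\frac{|Y'|b'^4}{|Z'|^2}\gtrsim\frac{|\Sigma|^2t^4}{|W|^3}\gtrsim\frac{E^2}{|W|^3},\qquad\frac{|Z'|}{b'}\lesssim\frac{|W|}{t}\lesssim\frac{N|W|^2}{E}.$$
By \eqref{Wenergy}, $\Theta'\gtrsim\Theta N/(\lambda K^3)=\Theta KL/\lambda$ and $|Z'|/b'\lesssim KN/\Theta$.
\end{proof}

\subsection{Three configurations}\label{section:end}

Apply Lemma \ref{theorem:good} repeatedly to obtain $A_0\supseteq A_1\supseteq\cdots$, where $A_{j+1}$ is the good subset of $A_j$. These sets have at least $N/4$ elements for $j\leq2\log N+2$. By \eqref{hrange}, some $j\leq2\log N$ satisfies $h(A_{j+2})\geq h(A_j)/2$. Hence there is $\lambda$ with
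$$\Delta\leq\lambda\lesssim h(A_{j+2})$$
such that, in both groups, $A_{j+2}$ is $\lambda$-good for $A_{j+1}$ and $A_{j+1}$ is $\lambda$-good for $A_j$.

We construct configurations on $A_{j+2}$, $A_{j+1}$ and $A_j$ in turn. Each will satisfy $|Z|/b\lesssim K^{5/3}$. This makes it admissible, because $K^{8/3}N=N^{5/3}/L^{2/3}\leq N^{5/3}/H^{4/3}$.

By the definition of $h$, in one of the groups there are $t$ and $T=T_t(A_{j+2})$ with
$$t\gtrsim\frac{\lambda N}{K\Delta},\qquad t^3|T|\gtrsim\frac{\lambda N^4}{K^2\Delta}.$$
Apply Lemma \ref{theorem:configuration} with $X=\Sigma=A_{j+2}$, $W=T$ and $M=t|T|$. This gives a configuration on $A_{j+2}$ with
$$\Lambda_0\gtrsim\frac{t^3|T|}{K^2N^3}\gtrsim\frac{\lambda L}{\Delta}\geq H^2\lambda,\qquad b_0\gtrsim\max\left\{t,\frac{t|T|}{N}\right\},\qquad\frac{|Z_0|}{b_0}\lesssim\frac Nt\lesssim K.$$
In particular $b_0^3\gtrsim t^3|T|/N\gtrsim N^3/K^2$. So $\Theta_0=\Lambda_0b_0$ satisfies both
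$$\Theta_0\gtrsim\frac{\lambda^2LN}{K\Delta^2}\qquad\text{and}\qquad\Theta_0\gtrsim\frac{N}{K^{2/3}}.$$

Lemma \ref{theorem:key}(ii), with $X=A_{j+2}$ and $U=A_{j+1}$, now gives a configuration on $A_{j+1}$ in the other group. By \eqref{assumption}, it satisfies
$$\Theta_1\gtrsim\frac{\lambda L^2N}{\Delta^2}\geq H^4\lambda N,\qquad\frac{|Z_1|}{b_1}\lesssim K^{5/3}.$$

Since $b_1\leq N$, we have $\Lambda_1\geq H\lambda$. So Lemma \ref{theorem:key}(ii) applies again, with $X=A_{j+1}$ and $U=A_j$. It gives a configuration on $A_j$ with
$$\Theta_2\gtrsim H^4KLN,\qquad\frac{|Z_2|}{b_2}\lesssim K.$$
But Lemma \ref{theorem:key}(i), with $X=U=A_j$, says that $\Theta_2\lesssim KN$. For large $C_0$ this is a contradiction.

Therefore \eqref{assumption} is false, and $N\lesssim K^4\Delta$. With $\Delta=K^{2/5}$ this gives $K\gtrsim N^{5/22}$, which is \eqref{sumproduct}. With $\Delta=1$ it gives $K\gtrsim N^{1/4}$, which is \eqref{diffratio}. \qed

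\end{document}
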